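\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cK{\mathcal{K}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\fd{\mathfrak{d}}
\def\ft{\mathfrak{t}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{center}
{\large\bf Equivariant projective models of proper algebraic spaces\\ in arbitrary characteristic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
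Chow's lemma is made equivariant without resolution of singularities. On an integral algebraic space which is proper over a field, over $\Z$, or over a finitely generated algebra over one of these, an ideal is found whose blow-up is projective and which is preserved by all automorphisms and all finite \'etale endomorphisms. Over an algebraically closed field it can be taken stable under the whole automorphism group scheme. The proof combines an estimate for jets along curves with a packing argument in the N\'eron--Severi space.
\end{abstract}

\section{Introduction}

Chow's lemma says that a proper variety becomes projective after a blow-up. The centre depends on many choices, and in general the symmetries of the variety are lost. Sumihiro \cite{Sum} showed that the action of a connected linear algebraic group can be kept, and Reichstein and Youssin \cite{RY} removed the connectedness assumption. Projective models for actions of general algebraic groups, over any field, were constructed by Brion \cite{Bri}.

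The full automorphism group is harder to treat. It may have infinitely many components, and it need not fix any big divisor class. Meng, Perroni and Zhang asked whether it always lifts to a projective model of a Moishezon manifold \cite[Question 1.4]{MPZ}. Jia and Meng \cite{JM} lifted the stabiliser of a big class. Recently Bakhtary gave canonical constructions, first for smooth threefolds and fourfolds \cite{Bak1} and then in general \cite{Bak2}, and answered the Moishezon question. That work also addresses a question of Rydh, quoted in \cite{Bak2}, on how far Chow's lemma can be made functorial.

Such towers of smooth blow-ups rest on principalisation of ideals in characteristic zero. As far as we know, the problem has remained open in positive and in mixed characteristic, where resolution of singularities is not available.

In this paper we solve it in all characteristics. Let $\Lambda$ be a field or $\Z$, and let $X$ be an integral algebraic space, proper over a finitely generated $\Lambda$-algebra $R$. We prove (Theorem~\ref{main}) that there is a non-zero coherent ideal $\fa\subset\cO_X$ such that
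\begin{quote}
the blow-up of $X$ along $\fa$ is projective over $R$, and $f^*\fa=\fa$ for every finite \'etale $\Lambda$-morphism $f:X\to X$.
\end{quote}
Nothing is assumed about the singularities of $X$. For automorphisms in characteristic zero this overlaps with \cite{Bak2}, but the statement for non-invertible $f$ appears to be new there too. We also lift actions of non-reduced group schemes with arbitrarily many components (Theorem~\ref{groupscheme}).

Our main tool is the linear action on the N\'eron--Severi space $N^1(X)$. To an ideal we attach the open set of classes which become ample on its blow-up after subtracting the exceptional divisor. If two of these sets meet, then the sum of the two ideals again has a projective blow-up; this idea comes from \cite{JM,Bak1}. Hence ideals which are maximal for this property have disjoint open sets. The new point is that the open sets belonging to one orbit of ideals are uniformly thick, and that their centres are bounded, for an invariant seminorm on a subspace of $N^1(X)$. Only finitely many of them fit, so the orbit is finite and its product is invariant.

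Section 2 collects facts on blow-ups and numerical classes. In Section 3 jets are used to produce the convex set that defines the seminorm. In Section 4 singular spaces are supplied with enough line bundles in an equivariant way. The projective model is obtained in Section 5, group schemes are treated in Section 6, and Section 7 lists some remaining problems.\\

\noindent{\it Notation}: $\Lambda$, $R$ and $X$ are always as above. If $\Lambda=\Z$ and a prime $p$ vanishes on $X$, we replace $\Lambda$ by $\mathbb F_p$, so that $X$ is flat over $\Lambda$. An \emph{ideal} is a non-zero coherent sheaf of ideals. The blow-up along $\fb$ is written $\pi_\fb:X_\fb\to X$, and $\cO(1)=\fb\cdot\cO_{X_\fb}$. We fix a monoid $\Sigma$ of finite \'etale $\Lambda$-endomorphisms of $X$, and call $\fb$ \emph{invariant} if $f^*\fb=\fb$ for all $f\in\Sigma$. Each $f$ is faithfully flat, so $f^*\fb\subset f^*\fc$ implies $\fb\subset\fc$.

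\section{Blow-ups and N\'eron--Severi spaces}

\noindent{\it Classical results}\\
We use the following three facts.
\begin{itemize}
\item[(C)] Some blow-up of $X$ is projective. For a proper morphism $Z\to X$ there is an ideal $I$ such that the strict transform of $Z$ is flat over $X_I$ \cite[\S5.7]{RG}.
\item[(A)] There is a proper, surjective, generically finite morphism $Z\to X$ from a regular integral scheme. This follows from (C) and \cite[Theorems 4.1 and 8.2]{dJ}.
\item[(N)] For a projective $R$-scheme $Y$, the real N\'eron--Severi space $N^1(Y)$ has finite dimension, ampleness is a numerical property, the ample cone is open and convex, and the sum of an ample and a nef class is ample \cite{Kle,Kee}.
\end{itemize}
A line bundle on a proper $R$-space is ample if sections of its powers have affine non-vanishing loci which cover the space. This condition does not involve the map to $\Spec R$, and it makes the space a projective $R$-scheme.

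A \emph{curve} in $X$ is a morphism $u:C\to X$, where $C$ is a smooth connected projective curve over some algebraically closed field. We put $L\cdot u=\deg u^*L$. These numbers define the usual notions of nefness and numerical equivalence over $R$. After a finite cover of $C$, a curve lifts along any proper surjective morphism. Therefore $N^1(X)$ injects into $N^1(Y)$ for a projective blow-up $Y$, and has finite dimension. For the same reason $f^*$ is injective on $N^1(X)$ for $f\in\Sigma$, and so it is bijective.\\

\noindent{\it Invariant ideals}\\
Normalisation and blowing up commute with \'etale base change. Hence $\Sigma$ acts by finite \'etale endomorphisms on the normalisation of $X$ and on the blow-up of any invariant ideal.

\begin{proposition}\label{reduce}
Let $\pi:X'\to X$ be the normalisation or the blow-up of an invariant ideal. If $X'$ has an invariant ideal with projective blow-up, then so has $X$.
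\end{proposition}

\begin{proof}
Let $\fb$ be such an ideal on $X'$. Suppose that $X'=X_J$. For large $n$ we have $\pi_*\cO(n)=J^n$, and the ideal $\fb'=\pi_*(\fb(n))\subset J^n$ generates $\fb(n)$. It is invariant by flat base change, and $X_{J\fb'}=X'_\fb$.

Suppose that $X'$ is the normalisation, and let $\fc$ be the conductor. Then $\fc\fb$ is an invariant ideal of both $X$ and $X'$. Its two Rees algebras agree in positive degrees, so $X_{\fc\fb}=X'_{\fc\fb}$. This is a blow-up of $X'_\fb$, hence projective.
\end{proof}

Now let $X$ be normal and $f\in\Sigma$. Choose a connected finite \'etale Galois cover $h:X'\to X$ which factors through $f$, and let $q_1,\dots,q_d:X'\to X$ be all the morphisms with $f\circ q_i=h$. For an ideal $\fc$, the sum of the $q_i^*\fc$ is stable under the Galois group. It therefore descends to an ideal $f_\natural\fc$ of $X$:
\begin{equation}\label{root}
h^*(f_\natural\fc)=\sum_i q_i^*\fc,\qquad\text{and in particular}\qquad f^*(f_\natural\fc)\supset\fc .
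\end{equation}
For an automorphism, $f_\natural$ is just the inverse of $f^*$.\\

\noindent{\it Projectivising ideals}

\begin{definition}
Let $\Amp(\fb)$ be the set of $\xi\in N^1(X)$ such that $\pi_\fb^*\xi+\cO(1)$ is ample on $X_\fb$. It is empty if $X_\fb$ is not projective. We call $\fb$ \emph{projectivising} if $\Amp(\fb)\neq\emptyset$, and \emph{maximal} if it is maximal for inclusion among projectivising ideals.
\end{definition}

By (N), the set $\Amp(\fb)$ is open and convex. Since $X$ is Noetherian, every projectivising ideal lies in a maximal one. The next statement is a form of the summation lemma of \cite[\S3]{JM} and \cite[\S2]{Bak1}. We include a proof which works in our generality.

\begin{proposition}\label{sum}
For any two ideals, $\Amp(\fb)\cap\Amp(\fb')\subset\Amp(\fb+\fb')$.
\end{proposition}

\begin{proof}
By openness and convexity it is enough to treat a rational class $\xi$. Take $n$ large and divisible, and a line bundle $L$ of class $n\xi$. Then $X_\fb$ is covered by affine opens $\{t\neq0\}$ with
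\[
t\in H^0(X_\fb,\pi_\fb^*L(n))=H^0(X,L\otimes\fb^n),
\]
and likewise for $\fb'$.

Put $\fc=\fb+\fb'$, and let $W\subset X_\fc$ be the open set where $\fb$ generates the invertible ideal $\fc\cO_{X_\fc}$. Define $W'$ in the same way from $\fb'$. Then $W\cup W'=X_\fc$. The natural morphism $W\to X_\fb$ is affine: over an \'etale chart $\Spec S$ of $X$, the preimage of $\Spec S[\fb/b]$, for $b\in\fb$, is $\Spec S[\fc/b]$.

Regard $t$ as a section of $\pi_\fc^*L(n)$. It vanishes outside $W$. Its non-vanishing locus is thus the preimage in $W$ of an affine open of $X_\fb$, and is affine. These loci cover $W$, and the ones coming from $\fb'$ cover $W'$. So $\pi_\fc^*L(n)$ is ample.
\end{proof}

\begin{corollary}\label{maximal}
Let $X$ be normal and $f\in\Sigma$.
\begin{itemize}
\item[\rm(i)] Distinct maximal ideals $\fb,\fb'$ have $\Amp(\fb)\cap\Amp(\fb')=\emptyset$.
\item[\rm(ii)] For every ideal, $f^*\Amp(\fb)\subset\Amp(f^*\fb)$.
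\item[\rm(iii)] If $\fb$ is maximal, then $f^*\fb$ is maximal.
\end{itemize}
\end{corollary}

\begin{proof}
Part (i) is immediate from Proposition~\ref{sum}. Part (ii) holds because $X_{f^*\fb}\to X_\fb$ is finite and pulls $\cO(1)$ back to $\cO(1)$.

For (iii), let $\fc\supset f^*\fb$ be projectivising, and put $\fd=f_\natural\fc$. Choose a rational $\xi\in\Amp(\fc)$ and write $\xi=f^*\zeta$. As in (ii), the class $h^*\zeta=q_i^*\xi$ lies in $\Amp(q_i^*\fc)$ for every $i$. Proposition~\ref{sum}, applied on $X'$, gives $h^*\zeta\in\Amp(h^*\fd)$. Now $X_\fd$ is the quotient of the projective scheme $X'_{h^*\fd}$ by a finite group, so $\zeta\in\Amp(\fd)$.

By \eqref{root} we have $f^*\fd\supset\fc\supset f^*\fb$. Hence $\fd\supset\fb$, and $\fd=\fb$ by maximality. It follows that $\fc=f^*\fb$.
\end{proof}

\begin{example}\label{hironaka}
Hironaka's non-projective threefold \cite[Appendix B, 3.4.1]{Har} contains disjoint curves $\ell_1,\ell_2$ whose sum is numerically zero. Flopping either curve gives a projective threefold, so the ideal $\fb_i$ of $\ell_i$ is projectivising. A class in $\Amp(\fb_1)$ is positive on $\ell_2$ and hence negative on $\ell_1$, and the reverse holds for $\Amp(\fb_2)$. For suitable choices an involution exchanges the two curves. The sum of the orbit is then $\fb_1+\fb_2=\cO_X$, which does not help, while the product $\fb_1\fb_2$ solves the problem. To use products for an infinite group, we have to find a finite orbit.
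\end{example}

\section{Jets along curves}

In this section $X$ is normal. We show that the translates of an effective line bundle cannot be very negative on a curve. The estimate is an algebraic relative of Demailly's attenuation of singularities \cite{Dem}, with jet sheaves in place of the tangent bundle.

Let $\cP$ be a coherent sheaf on $X$ and $u:C\to X$ a curve. Let $\mu_\cP(u)$ be the supremum of $0$ and of the degrees of the line bundles that have a non-zero map to $u^*\cP/\text{torsion}$. Put
\[
\delta_\cP(u)=\sup_\rho\frac{\mu_\cP(u\circ\rho)}{\deg\rho},
\]
where $\rho$ runs over the finite covers of $C$ by smooth connected curves. By definition,
\begin{equation}\label{cover}
\delta_\cP(u\circ\rho)\le\deg\rho\cdot\delta_\cP(u).
\end{equation}

\begin{lemma}\label{upper}
Let $\pi:Y\to X$ be a morphism from a projective $R$-scheme and $A$ an ample line bundle on $Y$. There is $c>0$ such that $\delta_\cP(\pi\circ v)\le c\,(A\cdot v)$ for all curves $v$ in $Y$.
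\end{lemma}

\begin{proof}
It suffices to prove the bound for $\mu_\cP$, since it then applies to all covers. Let $T\subset Y$ be an integral closed subscheme, and let $r$ be the generic rank of $\pi^*\cP|_T$. For large $c$ the sheaf $(\pi^*\cP|_T)^\vee\otimes A^c$ is globally generated. So there is a map
\[
\pi^*\cP|_T\longrightarrow(A^c|_T)^{\oplus r}
\]
which is an isomorphism on a dense open $T^\circ\subset T$. If $v$ sends the generic point of $C$ into $T^\circ$, then $v^*\pi^*\cP/\text{torsion}$ embeds in $(v^*A^c)^{\oplus r}$, which gives the bound. By Noetherian induction, finitely many sets $T^\circ$ cover $Y$.
\end{proof}

For a coherent sheaf $\cG$, let
\[
P^j(\cG)=\mathrm{pr}_{1*}\bigl(\mathrm{pr}_2^*\cG/I_\Delta^{j+1}\mathrm{pr}_2^*\cG\bigr)
\]
be its sheaf of $j$-jets, where $I_\Delta$ is the ideal of the diagonal in $X\times_\Lambda X$. It is coherent, and its formation commutes with \'etale $\Lambda$-morphisms. Its fibre at a geometric point $x:\Spec\kappa\to X$ is the stalk at $x$ of the pull-back of $\cG$ to $X_\kappa=X\times_\Lambda\Spec\kappa$, modulo $\mathfrak m_x^{j+1}$.

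\begin{proposition}\label{lower}
Let $L$ be a line bundle on $X$ with a non-zero section. There is a coherent sheaf $\cP$, with $f^*\cP\simeq\cP$ for all $f\in\Sigma$, such that
\[
L\cdot u\ge-\delta_\cP(u)\qquad\text{for every curve $u$ in $X$.}
\]
\end{proposition}

\begin{proof}
Let $s$ be the section. We first find a sheaf $\cG$ with $f^*\cG\simeq\cG$ for all $f\in\Sigma$, and a section $\sigma$ of $L\otimes\cG$, such that
\begin{equation}\label{germ}
\text{the germ of $\sigma$ on $X_\kappa$ is non-zero at every geometric point.}
\end{equation}
If $\Lambda$ is a field, take $\cG=\cO_X$ and $\sigma=s$. Then \eqref{germ} holds because $X$ is integral and $X_\kappa\to X$ is flat.

Let $\Lambda=\Z$. There are finitely many primes $p$ such that $s$ vanishes on a component of the fibre $X_p$. Let $\mathcal V$ be the set of all components of these fibres, and let $b$ bound the orders of $s$ along them. Put
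\[
\cG=\cO_X\oplus\bigoplus_{V\in\mathcal V}\bigoplus_{i=0}^{b}\cO_X(-iV)/\cO_X(-(i+1)V).
\]
Each $f\in\Sigma$ induces a surjection, hence a bijection, of the finite set $\mathcal V$. As $f$ is \'etale, $f^*\cG\simeq\cG$.

Let $\sigma$ consist of $s$ and, for each $V$, the class $s_V$ of $s$ in the summand with $i=\mathrm{ord}_V s$. Its other components are zero. In characteristic zero, and over the primes not selected, $s$ already satisfies \eqref{germ}. Every other point lies on some $V\in\mathcal V$. There $s_V$ is a non-zero section of a torsion-free $\cO_V$-module, so its germs are non-zero, and they stay so under the flat extension $\mathbb F_p\to\kappa$. This proves \eqref{germ}.

Consider the set of points where the $m$-jet of $\sigma$ is non-zero in the fibre of $P^m(L\otimes\cG)$. This set is constructible and increases with $m$. By \eqref{germ} and Krull's intersection theorem, these sets exhaust $X$. Since the constructible topology is compact, one of them equals $X$. Fix such an $m$ and put
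\[
\cP=\bigoplus_{j=0}^mP^j(\cG).
\]

Let $u:C\to X$ be a curve, let $\mathfrak i$ be the ideal of its graph in $C\times_\Lambda X$, and let $\mathrm{pr}$ be the projection to $X$. Define
\[
Q_j=\bigl(\mathrm{pr}^*\cG/\mathfrak i^{j+1}\mathrm{pr}^*\cG\bigr)/(\cO_C\text{-torsion}),\qquad Q_{-1}=0 .
\]
These are modules on $C\times_\Lambda X$. As an $\cO_C$-module, $Q_j$ is $u^*P^j(\cG)/\text{torsion}$. The section $\sigma$ gives compatible sections $\sigma_j$ of $Q_j\otimes\mathrm{pr}^*L$, and $\sigma_m\ne0$ by the choice of $m$.

Let $j$ be least with $\sigma_j\neq0$, and let $Q'$ be the kernel of $Q_j\to Q_{j-1}$. Then $\sigma_j$ is a section of $Q'\otimes\mathrm{pr}^*L$. The ideal $\mathfrak i$ kills $Q'$ at the generic point of $C$, and hence everywhere, because $Q_j$ has no torsion. Thus $Q'\otimes\mathrm{pr}^*L=Q'\otimes u^*L$. So $\sigma_j$ is a non-zero map $u^*L^{-1}\to Q_j$, and $-L\cdot u\le\mu_\cP(u)\le\delta_\cP(u)$.
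\end{proof}

\begin{corollary}\label{convex}
Let $L$ be a line bundle with a non-zero section. There is a convex set $\cK\subset N^1(X)$, containing $0$ and $L$, with the following properties.
\begin{itemize}
\item[\rm(a)] $f^*\cK=\cK$ for all $f\in\Sigma$.
\item[\rm(b)] If $\pi:Y\to X$ is a morphism from a projective $R$-scheme and $H$ is an ample rational class on $Y$, then there is $\ve>0$ such that $H+\ve\pi^*\eta$ is ample for all $\eta\in\cK$.
\end{itemize}
\end{corollary}

\begin{proof}
Take $\cP$ from Proposition~\ref{lower}, write $\delta=\delta_\cP$, and set
\[
\cK=\{\eta\in N^1(X)\mid\eta\cdot u\ge-\delta(u)\text{ for all curves }u\}.
\]
Since $f^*\cP\simeq\cP$, we have $\delta(f\circ u)=\delta(u)$, and so $f^*\cK\subset\cK$. Conversely, let $f^*\eta\in\cK$. Given $u$, choose a finite cover $\rho$ and a curve $u'$ with $f\circ u'=u\circ\rho$. By \eqref{cover},
\[
\deg\rho\cdot(\eta\cdot u)=f^*\eta\cdot u'\ge-\delta(u')=-\delta(u\circ\rho)\ge-\deg\rho\cdot\delta(u).
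\]
Thus $\eta\in\cK$. As $f^*$ is bijective, (a) follows.

By Lemma~\ref{upper}, there is $c>0$ such that $cH+\pi^*\eta$ is nef for all $\eta\in\cK$. By (N), property (b) holds with $\ve=1/(2c)$.
\end{proof}

\section{Construction of a big line bundle}

A singular proper space may have so few line bundles that no ideal is projectivising. In characteristic zero one would resolve it equivariantly. Here we use an alteration, which is not equivariant, and extract invariant ideals from it. We continue to assume that $X$ is normal.

Choose $Z\to X$ as in (A), and an ideal $I$ such that the strict transform $Z'$ of $Z$ is flat over $X_I$. Then $Z'\to X_I$ is finite and flat. Let $N$ be its degree.

\begin{lemma}\label{lift}
Let $g:U\to X$ be an \'etale morphism from a scheme of finite type, and $D$ an effective Weil divisor on $U$. On the blow-up of $U$ along $g^*I$ there is a Cartier divisor which equals $ND$ over $U\setminus V(g^*I)$.
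\end{lemma}

\begin{proof}
Denote base change along $g$ by a subscript $U$. The divisor $D$ is Cartier on the regular locus of $U$. Pull it back from there to $Z_U$ and take the closure. The result is a Cartier divisor, because $Z_U$ is regular. Pull this back to $Z'_U$ and take its norm along the finite flat morphism to the blow-up.

Over $U\setminus V(g^*I)$ we have $Z'_U=Z_U$. There the norm equals $ND$ on the regular locus, whose complement has codimension at least two.
\end{proof}

For a Weil divisor $e$ on a normal space, put $\ft(e)=\cO(e)\cdot\cO(-e)\subset\cO$, the product being that of fractional ideals. This ideal commutes with \'etale pull-back, and it does not change when a Cartier divisor is added to $e$. If $\ft(e)$ becomes invertible on a modification, then so does its factor $\cO(-e)$.

\begin{lemma}\label{finite}
Let $F$ be an effective Cartier divisor on a normal space $Y$ of finite type over $\Lambda$, and let $b\geq0$. Only finitely many ideals of $Y$ are \'etale locally of the form $\ft(e)$, with $e$ an effective divisor supported on $F$ whose multiplicities are at most $b$.
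\end{lemma}

\begin{proof}
Passing to an \'etale cover, we may assume that $Y$ is a Noetherian scheme. Let $\nu:F^\nu\to Y$ be the normalisation of $F_{\rm red}$. The divisors $e$ in question form an \'etale sheaf of sets, namely the direct image under the finite morphism $\nu$ of the constant sheaf $\{0,\dots,b\}$. This sheaf is constructible.

Its image under $e\mapsto\ft(e)$, in the \'etale sheaf of ideals, is a quotient of it and so is constructible as well \cite[Expos\'e IX, \S2]{SGA}. A constructible sheaf of sets on a Noetherian scheme has finitely many global sections.
\end{proof}

\begin{theorem}\label{big}
By finitely many normalisations and blow-ups of invariant ideals, $X$ can be transformed into a normal space which has a projectivising ideal.
\end{theorem}

\begin{proof}
\emph{The first blow-up.} Call an ideal \emph{adapted} if, on each member $U$ of some \'etale cover of $X$, it is a finite sum of ideals $g^*I$ for \'etale morphisms $g:U\to X$. The ideal $I$ is adapted, and a sum of two adapted ideals is adapted. So there is a largest adapted ideal $J$.

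For $f\in\Sigma$, both $f^*J$ and $f_\natural J$ are adapted, the latter by \eqref{root}. Hence
\[
f^*J\subset J\subset f^*(f_\natural J)\subset f^*J,
\]
and $J$ is invariant. Let $X_1$ be the normalisation of $X_J$, and write $J\cO_{X_1}=\cO(-F)$. The divisor $F$ is invariant.

Choose a dense affine open subscheme of $X$. Its complement has pure codimension one; let $D$ be this complement with its reduced structure. Let $D_1$ be its strict transform on $X_1$.

An invertible ideal which is a finite sum of ideals is locally equal to one of them. So $X_1$ has a finite \'etale covering family $\{W_\beta\}$ such that each $W_\beta$ lies over one of the charts $U$ for $J$, and $J\cO_{W_\beta}=(g^*I)\cO_{W_\beta}$ for a single \'etale $g:U\to X$. Thus $W_\beta$ maps to the blow-up of $U$ along $g^*I$.

Apply Lemma~\ref{lift} to $g$ and to the restriction of $D$ to the chart $U$. This gives a Cartier divisor $G_\beta$ on $W_\beta$ which equals $ND_1$ outside $F$. After subtracting a multiple of $F$ from $G_\beta$, we have
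\[
ND_1|_{W_\beta}=G_\beta+e_\beta ,
\]
with $e_\beta$ effective and supported on $F$. Let $b$ bound the multiplicities of all the $e_\beta$.

\smallskip
\emph{The second blow-up.} Let $\mathcal T$ be the finite set of ideals of $X_1$ described in Lemma~\ref{finite}. It contains $\ft(ND_1)$, whose restriction to $W_\beta$ is $\ft(e_\beta)$. For $f\in\Sigma$, the map $f^*$ sends $\mathcal T$ injectively to itself, and so permutes it. The product of the members of $\mathcal T$ is therefore invariant. It is the unit ideal outside $F$.

Let $X_2$ be the normalised blow-up of this product. On $X_2$ the ideal $\cO_{X_1}(-ND_1)$ becomes invertible. Let $B$ be the sum of the effective Cartier divisor it defines and the pull-back of $F$. Then
\[
X_2\setminus B\simeq X\setminus(D\cup V(J)),
\]
which is non-empty and quasi-affine.

\smallskip
\emph{A projectivising ideal.} By (C), there is a blow-up $\pi:Y\to X_2$ with an ample line bundle $A$. The non-zero coherent sheaf $\pi_*A^{-1}$ has a non-zero section on the quasi-affine set $X_2\setminus B$. This section extends to $X_2$ after twisting by $L=\cO(nB)$ for large $n$. Hence $A\simeq\pi^*L(-E)$ for an effective Cartier divisor $E$ on $Y$.

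The divisor $-E$ is $\pi$-ample. So for suitable $r>0$ the algebra $\bigoplus_{i\ge0}\pi_*\cO(-irE)$ is generated in degree one, and its relative $\mathrm{Proj}$ is $Y$. Since $X_2$ is normal, $\fc=\pi_*\cO(-rE)$ is an ideal. Thus $Y$ is the blow-up of $\fc$, with $\cO(1)=\cO(-rE)$, and $rL\in\Amp(\fc)$.
\end{proof}

\section{Packing in the N\'eron--Severi space and the projective model}

\begin{proposition}\label{orbit}
Let $X$ be normal and let $\fb$ be a maximal projectivising ideal. Then the set $\{f^*\fb\mid f\in\Sigma\}$ is finite.
\end{proposition}

\begin{proof}
Choose a rational class $\xi\in\Amp(\fb)$. For large and divisible $n$, the class $n\xi$ is represented by a line bundle $L$ with $H^0(X,L\otimes\fb^n)\neq0$. Let $\cK$ be the convex set attached to $L$ by Corollary~\ref{convex}.

Apply property (b) to $X_\fb$ and $H=\pi_\fb^*\xi+\cO(1)$. It gives $\ve>0$ with $\xi+\ve\cK\subset\Amp(\fb)$. By property (a) and Corollary~\ref{maximal}(ii),
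\begin{equation}\label{thick}
f^*\xi\in\tfrac1n\cK,\qquad f^*\xi+\ve\cK\subset\Amp(f^*\fb)\qquad(f\in\Sigma),
\end{equation}
with the same $\ve$ for all $f$.

Let $V$ be the span of $\cK$. The set $\cK-\cK$ is convex and symmetric and spans $V$. Hence
\[
\|\eta\|=\inf\{t>0\mid\eta\in t(\cK-\cK)\}
\]
is a seminorm on $V$. By \eqref{thick}, $\|f^*\xi\|\le1/n$ for all $f$.

Suppose that $\|f^*\xi-g^*\xi\|<\ve$ for some $f,g\in\Sigma$. Then $f^*\xi+\ve\eta=g^*\xi+\ve\eta'$ with $\eta,\eta'\in\cK$. By \eqref{thick}, this class lies in both $\Amp(f^*\fb)$ and $\Amp(g^*\fb)$. The two ideals are maximal by Corollary~\ref{maximal}(iii), so they coincide by Corollary~\ref{maximal}(i).

Therefore distinct ideals in the orbit give points of a ball in $V$ at mutual distance at least $\ve$. The quotient of $V$ by the kernel of the seminorm is a normed space of finite dimension, so there are only finitely many such points.
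\end{proof}

\begin{theorem}\label{main}
Let $\Lambda$ be a field or $\Z$, let $R$ be a finitely generated $\Lambda$-algebra, and let $X$ be an integral algebraic space proper over $R$. There is a non-zero coherent ideal $\fa\subset\cO_X$ such that $X_\fa$ is projective over $R$ and $f^*\fa=\fa$ for every finite \'etale $\Lambda$-endomorphism $f$ of $X$.

In particular, every such $f$ lifts to a finite \'etale endomorphism of $X_\fa$, and the whole group $\mathrm{Aut}_\Lambda(X)$ acts on $X_\fa$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the monoid of all these endomorphisms. By Proposition~\ref{reduce} and Theorem~\ref{big}, we may assume that $X$ is normal and has a projectivising ideal. Enlarge this ideal to a maximal one $\fb$.

By Proposition~\ref{orbit}, the orbit of $\fb$ is finite. Each $f^*$ maps the orbit injectively to itself, and hence permutes it. So the product $\fa$ of its members is invariant. Finally, $X_\fa$ is a blow-up of the projective scheme $X_\fb$, and is projective.
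\end{proof}

\begin{corollary}\label{birational}
Over any field, a group of birational transformations which acts by automorphisms on some proper model, possibly an algebraic space, acts by automorphisms on a normal projective model.
\end{corollary}

\begin{proof}
Take the normalisation of $X_\fa$.
\end{proof}

On such a model $Y$, iterates of an automorphism $f$ are computed by powers of the integer matrix $f^*$ on the N\'eron--Severi lattice. Thus the degrees $(f^n)^*H\cdot H^{\dim Y-1}$, for $H$ ample, satisfy a linear recurrence with integer coefficients.

\begin{remark}
Suppose that $X$ is regular, and let $U\subset X$ be a non-empty quasi-projective open subscheme with $f^{-1}(U)=U$ for all $f\in\Sigma$. Then Section 4 is not needed, and the blow-up can be chosen to be an isomorphism over $U$.

Indeed, by \cite[Corollaire 5.7.14]{RG} there is a blow-up $\pi:Y\to X$ with centre outside $U$ and an ample line bundle $A$ on $Y$. The reflexive hull of $\pi_*A^r$ is a line bundle $L$. So $\pi_*A^r=L\otimes\fc$ for an ideal $\fc$ which is trivial on $U$, and $L\in\Amp(\fc)$ for suitable $r$. A maximal ideal $\fb\supset\fc$ and all its translates are trivial on $U$.
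\end{remark}

\section{Infinitesimal symmetries}

In positive characteristic the automorphism group scheme may be non-reduced, and it is then not enough to lift its points. The standard remedy is the Frobenius morphism.

\begin{theorem}\label{groupscheme}
Let $X$ be an integral proper algebraic space over an algebraically closed field $k$. Let $G$ be a group scheme locally of finite type over $k$ which acts on $X$, for instance the automorphism group scheme. Then $X$ has a $G$-stable ideal with projective blow-up, and the action of $G$ lifts to this blow-up.
\end{theorem}

\begin{proof}
Take $\fa$ from Theorem~\ref{main}. The subspace $V(\fa)$ is stable under $G(k)$. A function on $G_{\rm red}\times V(\fa)$ which vanishes on every $\{g\}\times V(\fa)$, $g\in G(k)$, is zero. Hence $V(\fa)$ is stable under the subgroup scheme $G_{\rm red}$. In characteristic zero $G=G_{\rm red}$, and $\fa$ is the required ideal.

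In characteristic $p$, all local rings of $G$ at closed points are isomorphic. So the $q$-th power of the nilradical of $\cO_G$ vanishes for some $q=p^e$. The relative Frobenius morphism $G\to G^{(q)}$ then factors through $(G_{\rm red})^{(q)}$, and this group preserves the ideal $\fa^{(q)}$ of $X^{(q)}$.

The relative Frobenius morphism $X\to X^{(q)}$ is equivariant with respect to $G\to G^{(q)}$. Therefore the ideal $\fa^{[q]}=\fa^{(q)}\cO_X$ is $G$-stable. Its blow-up is a closed subspace of $X\times_{X^{(q)}}(X_\fa)^{(q)}$. It is thus finite over the projective scheme $(X_\fa)^{(q)}$, and is projective.

In both cases the action lifts, since blowing up commutes with the flat base change $G\to\Spec k$.
\end{proof}

\section{Concluding remarks}

We have shown that a proper algebraic space can be made projective without losing any of its automorphisms or finite \'etale endomorphisms, in every characteristic. The model is singular in general. Its construction involves the choice of an alteration and of a maximal ideal, and we do not claim that it commutes with base change. In these respects the canonical constructions of \cite{Bak1,Bak2} give more in characteristic zero.

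Two extensions remain open to us. The first concerns ramified finite endomorphisms, which do not preserve jet sheaves, so that Corollary~\ref{convex}(a) is no longer available. We do not know whether such an endomorphism always lifts to a projective model. The second concerns quasi-projective models of varieties in positive characteristic which are not proper over an affine base. There ampleness cannot be tested on complete curves, and Section 3 would need a replacement.

\end{document}
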